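\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\zc}{\mathfrak{z}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\Hom}{Hom}
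\DeclareMathOperator{\dv}{div}

\title{Equivariant Special Values with Wild Ramification\\ via a Syntomic Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an equivariant refinement of Milne's special value formula, including its $p$-part, for every finite \'etale Galois cover of a separated local complete intersection over $\F_p$, and at every integer. We assume neither properness, semi-simplicity, resolution of singularities, nor any bound on the ramification at infinity. For a wild cover with group $G$, the syntomic and Hodge terms need not be perfect over $\Z_p[G]$. We show that, with a large modulus along the boundary, they are canonically isomorphic modulo perfect complexes, and that the index of this isomorphism computes the equivariant zeta function. If $p\nmid|G|$, the singularities may be arbitrary. All remaining covers are treated by stratification.
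\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Milne's Formula, with and without a Group}
Let $X$ be a separated $\F_p$-scheme of finite type, with zeta function $\zeta(X,s)=Z(X,p^{-s})$. For $n\in\Z$ put $x=1-p^{n-s}$, and let $Z^*(X,n)$ be the leading coefficient of $\zeta(X,s)$ as a Laurent series in $x$. When $X$ is smooth and proper, the $p$-part of this number is given by
\begin{equation}\label{milne}
|Z^*(X,n)|_p^{-1}=\chi\big(R\Gamma(X,\Z_p(n)),e\big)\cdot\chi\big(R\Gamma(X,W\Omega/\mc N^{\ge n}W\Omega)\big).
\end{equation}
Milne \cite{Mi} proved this under a semi-simplicity hypothesis on Frobenius. Hyslop \cite{Hy} removed the hypothesis by defining $\chi(-,e)$ on a Grothendieck group. Mondal \cite{Mo} and Illusie have other ways of removing it; see \cite[\S5]{Zh} for a comparison.

For open or singular $X$ there are the conditional results of Geisser \cite{Ge}, and the results of \cite{MR,BT}. Hyslop also obtains a formula when a compactification and its boundary can be built by abstract blowups from suitable smooth proper schemes. Resolution of singularities in characteristic $p$ has recently been announced (see \cite{JS}); we make no use of it.

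Now let a finite group $G$ act on a separated finite type $\F_p$-scheme $Y$. For an irreducible representation $\rho$ of $G$, put
\[
Z_\rho(Y,t)=\exp\Big(\sum_{i\ge1}\frac{t^i}{i\,|G|}\sum_{g\in G}\operatorname{tr}\rho(g)\cdot\#\{y\in Y(\ol\F_p):g\,\Fr^i(y)=y\}\Big).
\]
These Artin $L$-functions are rational. They are the components of a unit $Z_G(Y,t)$ of the centre $\zc(\Q(t)[G])$. Let $Z_G^*(Y,n)\in\zc(\Q[G])^\times$ be the componentwise leading coefficient of $Z_G(Y,p^{-n}(1-x))$. Suppose that $Y\to X$ is a $G$-torsor. An equivariant form of \eqref{milne} should determine the class of $Z_G^*(Y,n)$ in
\[
\zc(\Q_p[G])^\times/\Nrd(\Z_p[G]^\times)\cong K_0(\Z_p[G],\Q_p[G]).
\]
This class records the valuations of all the leading terms, and also congruences among them.

The analogous problem at $\ell\ne p$ is solved \cite{Wi1}, as is the case $n=0$ at $p$ \cite{BK,Wi2}. For other twists, Witte's survey \cite{Wi2} points out that an equivariant generalization of Milne's formula is missing. The closest results we know concern $\varepsilon$-constants of tame covers \cite{Ch} and of weakly ramified covers of curves \cite{FK}, and abelian varieties over curves at $s=1$ \cite{BKK,KTTT}. The general formula of \cite{BKK} is proved up to torsion in the relative $K_0$-group.

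Wild ramification at infinity is a real obstacle. For the Artin--Schreier cover $\mathbb A^1\to\mathbb A^1$, $y\mapsto y^p-y$, the rational cohomology with compact support is one-dimensional. The character of a perfect $\Z_p[\Z/p]$-complex, however, is a multiple of the regular character. So no perfect integral model of this cohomology exists, even though a smooth compactification does (compare \cite{AC}).

\subsection{A Logarithm Modulo Perfect Complexes}
A \emph{compactification} of $Y$ will mean a proper $G$-scheme $\ol Y$ with a $G$-stable effective Cartier divisor $D$ whose complement is $Y$. One always exists: take a Nagata compactification $Y_1$, close up $Y$ in $\prod_{g\in G}Y_1$, and blow up the reduced boundary.

In \S3 we attach to $(\ol Y,D)$ complexes $\mc N^i_r$ of $\Z_p[G]$-modules. They are the Nygaard filtration on derived crystalline cohomology with modulus $rD$, with cohomology in negative degrees discarded. Put
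\[
C_r=\fib\big(\can-(1-x)\varphi_n:\mc N^n_r[[x]]\to\mc N^0_r[[x]]\big),\qquad A_r=(\mc N^0_r/\mc N^n_r)[[x]][-1].
\]
Thus $C_r/x$ is a syntomic complex with modulus, and the variable $x$ encodes the action of $e$. The complex $A_r$ is the Hodge term. Since Frobenius multiplies the modulus by $p$, there are equivalences
\[
\log:C_r/C_{r'}\simeq A_r/A_{r'}\qquad(1\le r\le r'\le pr).
\]
They generalize the isomorphism $(1+I^r)/(1+I^{2r})\cong I^r/I^{2r}$ for an ideal $I$. Indices and the Euler characteristics $\chi_G$ are defined in \S2.

\begin{theorem}\label{main}
Let $Y\to X$ be a $G$-torsor of separated finite type $\F_p$-schemes, and assume that
\begin{equation}\tag{H}\label{H}
X\text{ is a local complete intersection, or }p\nmid|G|.
\end{equation}
Let $(\ol Y,D)$ be any compactification and let $n\in\Z$. The following hold for all $r\gg0$.
\begin{enumerate}
\item The logarithm determines a canonical isomorphism $\lambda_r:C_r\to A_r$ modulo perfect complexes of $\Z_p[[x]][G]$-modules.
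\item We have $Z_G(Y,p^{-n}(1-x))=\ind(\lambda_r)$ modulo $\Nrd(\Z_p[[x]][G]^\times)$.
\item Put $r'=\lfloor 3r/2\rfloor$. The map $A_{r'}\to A_r$ factors through $P[[x]]$ for some perfect $\Z_p[G]$-complex $P$ with finite cohomology. For any such factorization, the complex
\[
Q=\fib\big(C_r\to C_r/C_{r'}\xrightarrow{\ \log\ }A_r/A_{r'}\to\cofib(P[[x]]\to A_r)\big)
\]
is perfect, and
\[
Z_G^*(Y,n)=\chi_G(Q,e)\cdot\chi_G(P)^{-1}\quad\text{in }K_0(\Z_p[G],\Q_p[G]).
\]
\end{enumerate}
\end{theorem}

In other words, modifying the syntomic and Hodge terms along the boundary in the same way makes both perfect, and Milne's formula then holds exactly. If $G=1$ and $X$ is smooth and proper, we recover \eqref{milne}.

The proof first identifies the zeros and poles of the index, one character at a time. This leaves an error term which is a unit in a maximal order. The main point is that the index does not change when the weight $n$ is raised and the variable is rescaled. Raising the weight makes the error term so close to $1$ that it is the reduced norm of a unit of the group ring.

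\begin{remark}
The filtration by modulus is a case of the filtered prismatic cohomology of Antieau--Krause--Nikolaus \cite{AKN}, although we construct it directly. Flach--Krause--Morin \cite{FKM} used that theory to define a syntomic logarithm. Matching open subgroups with lattices in a Lie algebra follows \cite{BKK}, and is close in spirit to \cite{Ta}. The vanishing of $\varphi_n$ modulo $p$ on deeper Nygaard steps is used as in \cite{AMMN}.
\end{remark}

\subsection{Finite Type Schemes and Curves}
The theorem yields a formula for every cover of finite type schemes.

\begin{corollary}\label{ft}
Let $Y\to X$ be any $G$-torsor of separated finite type $\F_p$-schemes.
\begin{enumerate}
\item If $p\nmid|G|$, for instance if $G=1$, then for every compactification and every $r\ge1$,
\[
Z_G^*(Y,n)=\chi_G(C_r,e)\cdot\chi_G(\mc N^0_r/\mc N^n_r).
\]
\item In general, $Z_G^*(Y,n)=\prod_i\chi_G(Q_i,e)\chi_G(P_i)^{-1}$, where $P_i,Q_i$ are attached by Theorem \ref{main} to the strata of any finite partition of $X$ into smooth locally closed subschemes.
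\end{enumerate}
\end{corollary}

For curves at $s=1$, the formula involves only ray class groups and coherent cohomology. Here $\Iw$ denotes the Iwasawa-theoretic form of $p$-completed \'etale cohomology, defined in \S4.4.

\begin{theorem}\label{curves}
Let $\pi:\ol Y\to\ol X$ be a Galois cover of smooth projective curves with group $G$, \'etale over the complement $X$ of an effective divisor $\Sigma$, and put $Y=\pi^{-1}X$. Let $\mc L_0\subseteq\pi_*\mc O_{\ol Y}$ be a locally projective $\mc O_{\ol X}[G]$-submodule which equals $\pi_*\mc O_Y$ over $X$. For $r\gg0$ and $\mc L=\mc L_0(-r\Sigma)$, the complex $\Iw(1+\mc L)$ is perfect, and
\[
Z_G^*(Y,1)=\chi_G\big(\Iw(1+\mc L)[-1],e\big)\cdot\chi_G\big(R\Gamma(\ol X,\mc L)\big)\quad\text{in }K_0(\Z_p[G],\Q_p[G]).
\]
\end{theorem}

Such an $\mc L_0$ exists by the normal basis theorem, however wild the ramification is.

\begin{remark}
Two limitations should be stated. When \eqref{H} fails, we obtain only the product over strata in Corollary \ref{ft}(2), and not a formula in terms of one pair of complexes attached to $Y$. Also, our complexes are not the cdh sheafifications used in \cite{Hy}, and we prove no finiteness statement about those.
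\end{remark}

\subsection{Conventions and Notation}
Derived categories are stable $\infty$-categories, with cohomological grading. Quotients of complexes are cofibers, completeness is derived completeness, and $V[[t]]=\prod_{i\ge0}Vt^i$. A \emph{tower} is a diagram $\cdots\to V_2\to V_1$. An element $g\in G$ acts on cohomology by $(g^{-1})^*$. Throughout, $p^b$ is the exact power of $p$ dividing $|G|$, and $k=\ol\F_p$.

\section{Equivariant Euler Characteristics}

\subsection{Perfect Complexes}
Let $O$ be $\Z_p$ or a power series ring in one variable over $\Z_p$, with fraction field $K$. Let $\mc D_O$ be the category of $O[G]$-complexes whose total cohomology is finitely generated and $O$-torsion. Let $\mc P_O\subseteq\mc D_O$ be the thick subcategory of complexes which are perfect over $O[G]$. The two categories coincide if $p\nmid|G|$. Put
\[
\mc U_O=\zc(K[G])^\times/\Nrd(O[G]^\times).
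\]
By completeness $K_0(O[G])=K_0(\Z_p[G])$, and this group injects into $K_0(K[G])$ \cite[\S16.1]{Se}. The localization sequence therefore identifies $K_0(\mc P_O)$ with the cokernel of $K_1(O[G])\to K_1(K[G])$. As $O[G]$ is semilocal, the reduced norm induces a homomorphism
\[
\ch:K_0(\mc P_O)\to\mc U_O.
\]
We normalize it so that the cokernel of an injective endomorphism $f$ of a finitely generated projective module, placed in degree $0$, maps to $\Nrd(f)$.

For $V\in\mc D_{\Z_p[[t]]}$, let $\dv_\rho V$ be the divisor on the open unit disc given by the alternating sum of the cycles of the torsion modules $\Hom_G(\rho,H^q(V)\otimes\ol\Q_p)$. It depends only on $V[1/p]$. Functoriality of the localization sequence gives three facts.
\begin{enumerate}
\item[(E1)] The map $\ch$ commutes with derived base change along injective local homomorphisms $O\to O'$.
\item[(E2)] For $V\in\mc P_{\Z_p[[t]]}$, the $\rho$-component of $\ch(V)$ has divisor $\dv_\rho V$.
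\item[(E3)] If moreover $V/t$ has finite cohomology, then $\ch(V)$ has a representative which is regular and invertible at $t=0$, and whose value there represents $\ch(V/t)$.
\end{enumerate}
For (E3), use the local ring $\Z_p[[t]]_{(t)}$ in place of $K$, and map it to its residue field $\Q_p$.

\begin{definition}
For $P\in\mc P_{\Z_p}$ put $\chi_G(P)=\ch(P)$. For $Q\in\mc P_{\Z_p[[x]]}$, let $\chi_G(Q,e)\in\mc U_{\Z_p}$ be the componentwise leading coefficient of $\ch(Q)$ at $x=0$.
\end{definition}

This is well defined, since the leading coefficient of $\Nrd(u)$ is $\Nrd(u(0))$ for a unit $u$. It is the usual way to take leading terms in non-commutative Iwasawa theory \cite{BV}, and it needs no semi-simplicity.

\begin{remark}
For $G=1$, the complex $Q/x$ is a module over $R\mathrm{End}_{\Z_p[[x]]}(\Z_p)\simeq C(S^1,\Z_p)$, and $\chi_G(Q,e)$ agrees with Hyslop's $\chi(Q/x,e)$ up to $\Z_p^\times$. Indeed, both are multiplicative in cofiber sequences, are trivial on $\Z_p[[x]]/x$, and equal $\prod_q|H^q(Q/x)|^{(-1)^q}$ when these groups are finite. Objects of these two kinds generate $K_0(\mc P_{\Z_p[[x]]})$.
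\end{remark}

\subsection{The Index of a Frobenius Pair}
An isomorphism $\lambda:V\to V'$ in the Verdier quotient $\mc D_O/\mc P_O$ can be written as $g^{-1}f$, where $f:V\to E$ and $g:V'\to E$ have fibers in $\mc P_O$. Define
\[
\ind(\lambda)=\ch(\fib f)/\ch(\fib g).
\]
Any two presentations have a common refinement, obtained by composing with maps out of $E$ with perfect fiber. So the index is well defined. If $V$ and $V'$ are perfect, it equals $\ch(V)/\ch(V')$.

\begin{definition}
A tower $V_\bullet$ in an additive category is \emph{null} if there is $c\ge1$ such that $V_{r+c}\to V_r$ is zero for all $r\ge c$. A tower in $\mc D_O$ is \emph{nearly perfect} if it is null in the homotopy category of $\mc D_O/\mc P_O$, that is, if these maps factor through objects of $\mc P_O$.
\end{definition}

Null towers are closed under extensions, by adding the constants. In an abelian category they are also closed under subquotients.

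\begin{definition}
A \emph{Frobenius pair} $\mc F=(N,M,\iota,\phi)$ consists of two towers of $O[G]$-complexes and maps of towers $\iota:N_r\to M_r$ and $\phi:N_r\to M_{pr}$. Writing $\phi$ also for its composite with $M_{pr}\to M_r$, put
\[
C_r(\mc F)=\fib(\iota-\phi),\qquad A_r(\mc F)=\fib(\iota).
\]
The pair is \emph{admissible} if $C_\bullet$ and $A_\bullet$ are nearly perfect towers in $\mc D_O$.
\end{definition}

For $1\le r\le r'\le pr$, the map induced by $\phi$ factors as
\[
N_r/N_{r'}\to M_{pr}/M_{pr'}\to M_{r'}/M_{r'}=0\to M_r/M_{r'}.
\]
This null-homotopy gives an equivalence
\begin{equation}\label{log}
\log:C_r/C_{r'}\simeq A_r/A_{r'},
\end{equation}
natural in $(r,r')$ and in $\mc F$. It is the identity when $\phi=0$.

\begin{proposition}\label{index}
Let $\mc F$ be admissible, and let $c$ be a constant for both towers. Suppose $r>2c$ and $r+c\le r'\le2r-c$.
\begin{enumerate}
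\item In $\mc D_O/\mc P_O$ there is a unique homotopy class $\lambda_r:C_r\to A_r$ lifting the composite $C_r\to C_r/C_{r'}\simeq A_r/A_{r'}$. It is an isomorphism, and it does not depend on $r'$.
\item Let $A_{r'}\to P\to A_r$ be a factorization of the transition map with $P\in\mc P_O$, and put
\[
Q=\fib(C_r\to C_r/C_{r'}\simeq A_r/A_{r'}\to A_r/P).
\]
Then $Q\in\mc P_O$ and $\ind(\lambda_r)=\ch(Q)/\ch(P)$.
\item The element $\ind(\mc F):=\ind(\lambda_r)$ does not depend on $r$.
\item For a cofiber sequence $\mc F'\to\mc F\to\mc F''$ of admissible pairs, $\ind(\mc F)=\ind(\mc F')\ind(\mc F'')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Work in the quotient category. Since $A_{r'}\to A_r$ is zero, $A_r\to A_r/A_{r'}$ is a split monomorphism, which gives uniqueness. The obstruction to existence is a map $C_r\to A_{r'}[1]$. As $r'+c\le pr$, naturality of \eqref{log} factors it as
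\[
C_r\to C_r/C_{r'+c}\simeq A_r/A_{r'+c}\to A_{r'+c}[1]\to A_{r'}[1],
\]
and the last map is zero. Exchanging $C$ and $A$ gives a map in the other direction, which is inverse to $\lambda_r$ by uniqueness. A lift for $r'$ is also a lift for $r+c$, so $\lambda_r$ does not depend on $r'$.

(2) In the quotient, the displayed map $C_r\to A_r/P$ is $\lambda_r$ followed by the isomorphism $A_r\to A_r/P$. Hence its fiber is perfect, and the two maps present $\lambda_r$.

(3) Choose $r'$ with $r+1+c\le r'\le2r-c$, and a factorization $A_{r'}\to P\to A_{r+1}$. Use it for both $r$ and $r+1$. The square
\[
\begin{array}{ccc}
C_{r+1}&\longrightarrow&A_{r+1}/P\\
\downarrow&&\downarrow\\
C_r&\longrightarrow&A_r/P
\end{array}
\]
induces the equivalence \eqref{log} on vertical cofibers. So the two complexes $Q$ agree.

(4) Take a common constant $c$, take $r\ge3c$, and put $r'=r+2c$. Choose factorizations $A'_{r'}\to P'\to A'_{r+c}$ and $A_{r+c}\to P\to A_r$. The chain
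\[
A'_{r'}\to P'\to A'_{r+c}\to A_{r+c}\to P\to A_r
\]
factors the transition map $(A'_{r'}\to A_{r'})\to(A'_r\to A_r)$ of the arrow category through $(P'\to P)$. Passing to cofibers gives a factorization for $\mc F''$ through $P''=P/P'$. By naturality of \eqref{log} we obtain a cofiber sequence $Q'\to Q\to Q''$, and (2) applies.
\end{proof}

By (2) and (E1), admissibility and the index are preserved by base change along an injective local homomorphism. An admissible pair with $M=0$ has index $1$.

\section{Syntomic Complexes with Modulus}

\subsection{The Filtered de Rham--Witt Complex}
A \emph{filtered ring} is an $\F_p$-algebra $R$ with a decreasing multiplicative filtration such that $\Fil^rR=R$ for $r\le0$. Its Rees algebra $\mc R=\bigoplus_{r\in\Z}\Fil^rR$ is a graded $\F_p[\tau]$-algebra, with $\tau$ in degree $-1$. Write $L\Omega^j_r$ for the degree $r$ part of $L\Omega^j_{\mc R/\F_p[\tau]}$. Multiplication by $\tau$ makes these complexes into a tower.

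\begin{proposition}\label{dRW}
There is a functorial diagram of $p$-complete complexes $N^i_r(R)$, for $i\in\Z$ and $r\ge0$, with transition maps lowering either index and with $N^i_r=N^0_r$ for $i\le0$. Write $\can$ for the maps lowering $i$. There are maps of towers $\varphi_i:N^i_r\to N^0_{pr}$, and the following hold naturally in $R$ and $r$.
\begin{enumerate}
\item[(a)] $\varphi_n\circ\can=p^{m-n}\varphi_m$ for $m\ge n$.
\item[(b)] For $i\ge0$, $N^i_r/N^{i+1}_r$ has a finite filtration with graded pieces $L\Omega^j_r[-j]$, $0\le j\le i$. The complex $N^0_r/p$ has an exhaustive increasing filtration with graded pieces $L\Omega^j_{\lceil r/p\rceil}[-j]$, $j\ge0$.
\item[(c)] $N^i(R):=N^i_0(R)$ is the Nygaard filtration on the derived de Rham--Witt complex of the underlying ring, with its divided Frobenius. Moreover $N^i_0(R)/N^i_1(R)\simeq N^i(R/\Fil^1R)$.
\end{enumerate}
\end{proposition}

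\begin{proof}
First let $R=\F_p[z_1,\dots,z_a]$, filtered by assigning weights $w_l\in\Z_{\ge0}$ to the variables. The complex $W\Omega_R$ is a completed direct sum of subcomplexes indexed by multidegrees $\kappa\in\Z_{\ge0}[1/p]^a$ (\cite[I.2]{Il}, \cite[\S2]{LZ}). Here $F$ multiplies $\kappa$ by $p$, and $V$ divides it by $p$. Let $\Fil^rW\Omega_R$ be the direct factor on which $\sum w_l\kappa_l\ge r$.

This factor has an intrinsic description. For $f\in\Fil^vR$, give $V^h[f]$ and $dV^h[f]$ the weight $v/p^h$. Then $\Fil^rW\Omega_R$ is the closed span of products of such elements with total weight at least $r$. One inclusion holds because the basic Witt differentials are such products. The other holds because $[f]\in\Fil^vW(R)$, by homogeneity of the Witt addition polynomials. Hence the filtration is functorial for all filtered maps between weighted polynomial rings.

Let $N^i_r=\Fil^r\cap\mc N^{\ge i}W\Omega_R$. The Nygaard filtration here is $p^{i-j-1}VW\Omega^j$ in degrees $j<i$, and $W\Omega^j$ in degrees $j\ge i$. Let $\varphi_i=p^{-i}\varphi$, where $\varphi$ is induced by the absolute Frobenius. It multiplies multidegrees by $p$, and (a) is clear.

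The maps $W\Omega_R/p\to\Omega_R$ and $\varphi_i:\mc N^{\ge i}/\mc N^{\ge i+1}\to\tau^{\le i}\Omega_R$ are quasi-isomorphisms (\cite[I.3.15]{Il}, \cite[Lemma 8.2]{BMS}). On direct factors they give
\[
N^0_r/p\simeq\Fil^r\Omega_R,\qquad N^i_r/N^{i+1}_r\simeq\tau^{\le i}\Fil^{pr}\Omega_R.
\]
The Cartier isomorphism identifies $H^j(\Fil^r\Omega_R)$ with $\Fil^{\lceil r/p\rceil}\Omega^j_R$. The Rees algebra is polynomial over $\F_p[\tau]$, and $\Fil^r\Omega^j_R=L\Omega^j_r$. This proves (b).

The same quasi-isomorphisms show that the factor of $\mc N^{\ge i}W\Omega_R$ attached to any set of non-integral multidegrees is acyclic. Multidegrees of weight strictly between $0$ and $1$ are non-integral. Those of weight $0$ give $\mc N^{\ge i}W\Omega_{R/\Fil^1}$. This proves (c).

For general $R$, take the $p$-completed left Kan extension from weighted polynomial rings. It is computed by a simplicial resolution which is a resolution on every $\Fil^r$. Such a resolution induces polynomial resolutions of $R$, of $R/\Fil^1R$ and of $\mc R$. So all three properties persist.
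\end{proof}

Let $S$ be a separated finite type $\F_p$-scheme with a quasi-coherent ideal $I$, and filter $\mc O_S$ by the powers of $I$. By (b), the complexes $N^i_r$ satisfy Zariski descent. We write $N^i_r(S,I)$ for their global sections.

\begin{definition}
For a compactification $(\ol Y,D)$, put $\mc N^i_r=\tau^{\ge0}N^i_r(\ol Y,\mc O(-D))$. These complexes inherit the maps $\can$ and $\varphi_i$, and property (a).
\end{definition}

\begin{remark}\label{lci}
Suppose that $S$ is a local complete intersection and $I$ is locally generated by a nonzerodivisor $f$. Then $\mc R$ is locally $\mc O_S[\tau,y]/(\tau y-f)$, and $L\Omega^j_r[-j]$ lies in degrees $[0,j]$. By (b), $N^i_r(S,I)$ lies in degrees $\ge0$. So the truncation does nothing when $\ol Y$ is a local complete intersection.
\end{remark}

\subsection{Coherent Towers}
For $(S,I)$ as above, the cohomology sheaves of $L\Omega^j_{\mc R/\F_p[\tau]}$ are coherent graded $\mc R$-modules. Off $V(I)$ this complex is $L\Omega^j_S[\tau^{\pm1}]$.

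\begin{lemma}\label{rees}
Let $\mc M$ be a coherent graded $\mc R$-module. Each $\mc M_r$ is coherent over $\mc O_S$. If $\mc M$ vanishes off $V(I)$, the tower $\mc M_\bullet$ is null. If $I$ is invertible, then $I\otimes\mc M_r\to\mc M_{r+1}$ is an isomorphism for $r\gg0$.
\end{lemma}

\begin{proof}
The module $\mc M_{\ge0}$ is finitely generated over $\bigoplus_{r\ge0}I^r$, which is generated in degree one. Thus $\mc M_{r+c}=\mc R_c\mc M_r$ for large $r$, and so $\tau^c\mc M_{r+c}=I^c\mc M_r$. If $\mc M$ vanishes off $V(I)$, this is zero for a fixed large $c$. If $I$ is invertible, $\bigoplus_{r\ge0}I^r$ is locally a polynomial ring in one variable. That variable acts bijectively on a finitely generated graded module in large degrees.
\end{proof}

Consequently, let $S$ be proper, and let $\mc K$ be a complex of graded $\mc R$-modules whose cohomology is coherent and vanishes off $V(I)$. Since $S$ has finite cohomological dimension,
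\begin{equation}\label{nullcoh}
H^q(S,\mc K_\bullet)\text{ is a null tower of finite groups, for each }q.
\end{equation}

From now on in this section, $Y\to X$ and $(\ol Y,D)$ are as in Theorem \ref{main}. Freeness of the action is used in the next lemma.

\begin{lemma}\label{free}
There is $c$ such that, for every $G$-equivariant coherent sheaf $\mc M$ on $\ol Y$, the map $R\Gamma(\ol Y,\mc M(-cD))\to R\Gamma(\ol Y,\mc M)$ factors through an object of $\mc P_{\Z_p}$.
\end{lemma}

\begin{proof}
Fix $h>\dim X$. Truncating a free resolution of $\F_p$ gives a cofiber sequence $T\to\F_p\to J[h]$, where $T$ is a finite complex of finite free $\F_p[G]$-modules and $J$ is a finite module. The obstruction to lifting $\mc O(-cD)\to\mc O$ equivariantly to $\mc O\otimes T$ lies in $H^h([\ol Y/G],\mc O(cD)\otimes J)$, compatibly in $c$. The colimit of these groups is the $h$-th cohomology of a coherent sheaf on $[Y/G]=X$, which is zero. So a lift exists for some $c$.

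Tensoring with $\mc M$, our map factors through $R\Gamma(\ol Y,\mc M)\otimes_{\F_p}T$. This complex is perfect over $\F_p[G]$, hence over $\Z_p[G]$.
\end{proof}

\begin{proposition}\label{graded}
For $m\ge n$, the complexes $\mc N^n_r/\mc N^m_r$ form a nearly perfect tower in $\mc D_{\Z_p}$.
\end{proposition}

\begin{proof}
It suffices to treat $\mc N^i_r/\mc N^{i+1}_r$ with $i\ge0$. We use the following consequence of the long exact sequence.
\begin{quote}
$(*)$ For a cofiber sequence $V'\to V\to V''$, the cofiber of $\tau^{\ge0}V'\to\tau^{\ge0}V$ lies in degrees $\ge-1$. Its truncation $\tau^{\ge0}$ is $\tau^{\ge0}V''$, and its $H^{-1}$ is a quotient of $H^{-1}(V'')$.
\end{quote}
By Proposition \ref{dRW}(b), the global complex $N^i_r/N^{i+1}_r$ is bounded above with finite cohomology groups. So $(*)$ shows that $\mc N^i_r/\mc N^{i+1}_r\in\mc D_{\Z_p}$. If $p\nmid|G|$ we are done. Assume then that $X$, and hence $Y$, is a local complete intersection.

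Call a tower $V_\bullet$ of bounded above complexes with finite cohomology groups \emph{good} if $H^q(V_\bullet)$ is null for each $q<0$ and $\tau^{\ge0}V_\bullet$ is nearly perfect. In $(*)$, if $V''$ is good, then the cofiber of the truncations is nearly perfect. It follows that good towers are closed under extensions. It also follows that we need only show that $R\Gamma(\ol Y,\mc E_\bullet)$ is good, where $\mc E_r=L\Omega^j_r[-j]$.

The complex $\tau^{<0}\mc E_r$ vanishes on $Y$. Its global sections therefore form a good tower, by \eqref{nullcoh}. Now let $0\le q\le j$ and $\mc M_r=\mc H^q(\mc E_r)$. By Lemma \ref{rees}, for large $r$ the transition map $\mc M_{r+c}\to\mc M_r$ is the natural map $\mc M_r(-cD)\to\mc M_r$. So $R\Gamma(\ol Y,\mc M_\bullet)[-q]$ is nearly perfect by Lemma \ref{free}. It lies in degrees $\ge0$, so it is good. The tower $R\Gamma(\ol Y,\mc E_\bullet)$ is a finite extension of these towers.
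\end{proof}

\subsection{Raising the Weight}
For $\alpha\in O$, consider the Frobenius pair
\[
\mc F^n(\alpha)=(\mc N^n\hat\otimes O,\ \mc N^0\hat\otimes O,\ \can,\ \alpha\varphi_n),
\]
where tensor products are completed at the maximal ideal of $O$. The towers of Theorem \ref{main} are those of $\mc F^n(1-x)$ over $\Z_p[[x]]$. By Proposition \ref{dRW}(a), for $m\ge n$ there is a cofiber sequence of pairs
\begin{equation}\label{raise}
\mc F^m(p^{m-n}\alpha)\to\mc F^n(\alpha)\to\big((\mc N^n/\mc N^m)\hat\otimes O,\,0,\,0,\,0\big).
\end{equation}
Multiplication by $p^h$ is naturally null modulo $p^h$. Taking $m=n+h$, we therefore obtain a cofiber sequence of towers
\begin{equation}\label{modp}
\big((\mc N^0/\mc N^{n+h})[-1]\hat\otimes O\big)/p^h\to C_\bullet(\mc F^n(\alpha))/p^h\to\big((\mc N^n/\mc N^{n+h})\hat\otimes O\big)/p^h.
\end{equation}
(If $n+h<0$, the first term is read as zero.) Both sequences use only property (a), so they also hold before truncation.

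\begin{proposition}\label{adm}
The pairs $\mc F^m(t)$ over $\Z_p[[t]]$, for $m\ge0$, and $\mc F^n(1-x)$ over $\Z_p[[x]]$, for $n\in\Z$, are admissible. If $m>n$ and $m\ge0$, then $\ind\mc F^n(1-x)$ is the image of $\ind\mc F^m(t)$ under $t\mapsto p^{m-n}(1-x)$.
\end{proposition}

\begin{proof}
Consider $\mc F^m(t)$. Its tower $A_\bullet$ is nearly perfect by Proposition \ref{graded}. The complex $C_r$ is $t$-complete, and $C_r/t=(\mc N^0_r/\mc N^m_r)[-1]$ has finite total cohomology. So $C_r$ is perfect and torsion over $O=\Z_p[[t]]$. If $b=0$, nothing more is needed.

Suppose $b>0$. Multiplication by $|G|$ on $C_r$ factors through $\Z_p[G]\otimes C_r\in\mc P_O$. Hence $C_r\to C_r/p^b$ is a split monomorphism in $\mc D_O/\mc P_O$. The tower $C_\bullet/p^b$ is nearly perfect by \eqref{modp} and Proposition \ref{graded}. Therefore so is $C_\bullet$.

The substitution $t\mapsto p^{m-n}(1-x)$ is an injective local homomorphism, and it carries $\mc F^m(t)$ to $\mc F^m(p^{m-n}(1-x))$. The last pair in \eqref{raise} is admissible of index $1$. Thus $\mc F^n(1-x)$ is admissible, and Proposition \ref{index}(4) gives its index.
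\end{proof}

\section{Special Values}

\subsection{Zeros and Poles}
In this subsection $m\ge0$ is fixed, and we work with the untruncated complexes. For a proper scheme $S$ and a closed subscheme $B=V(I)$, put
\[
C_r(S,I)=\fib\big(\can-t\varphi_m:N^m_r(S,I)[[t]]\to N^0_r(S,I)[[t]]\big),\qquad T(S)=C_0(S,I)[1/p].
\]
The complex $T(S)$ does not depend on $I$. The cofiber of $\can$ is killed by a power of $p$, so
\begin{equation}\label{T}
T(S)=\fib\big(1-p^{-m}t\varphi\text{ acting on }N^0(S)[[t]][1/p]\big).
\end{equation}
Put $T(S,B)=\fib(T(S)\to T(B))$. By Proposition \ref{dRW}(c) and \eqref{log},
\[
T(S,B)\simeq C_r(S,I)[1/p]\qquad\text{for every }r\ge1.
\]

\begin{lemma}[Excision]\label{exc}
Let $f:S'\to S$ be a morphism of proper schemes, invariant under an action of a finite group $\Gamma$ on $S'$. Suppose that $f$ is a $\Gamma$-torsor over $S\setminus B$, and put $B'=f^{-1}B$. Assume either that $\Gamma=1$, or that $S'$ is smooth and $B'$ is a Cartier divisor. Then $T(S,B)\to T(S',B')^\Gamma$ is an equivalence.
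\end{lemma}

\begin{proof}
Put $I'=I\mc O_{S'}$ and
\[
K^i_r=\cofib\big(N^i_r(S,I)\to N^i_r(S',I')^{h\Gamma}\big).
\]
For $i\ge0$, the quotient $K^i_r/K^{i+1}_r$ has a finite filtration with graded pieces $R\Gamma(S,\mc K^j_r)[-j]$, where
\[
\mc K^j=\cofib\big(L\Omega^j_{\mc R/\F_p[\tau]}\to(Rf_*L\Omega^j_{\mc R'/\F_p[\tau]})^{h\Gamma}\big).
\]
The map $\operatorname{Spec}\mc R'\to\operatorname{Spec}\mc R$ is proper, because $\mc R'$ is a quotient of $f^*\mc R$. If $\Gamma\ne1$, the complex upstairs is bounded by Remark \ref{lci}. In either case $\mc K^j$ has coherent cohomology, and this vanishes off $B$ by \'etale descent. By \eqref{nullcoh}, every $H^q(K^i_\bullet/K^{i+1}_\bullet)$ is a null tower of finite groups.

Let $C_r$ and $A_r$ be the towers of the pair $(K^m[[t]],K^0[[t]],\can,t\varphi_m)$. Fix $q$ and put $M_r=H^q(C_r)$. This module is $t$-complete, and its ordinary quotient by $t$ embeds in the finite group $H^q(C_r/t)$. So it is finitely generated over $\Z_p[[t]]$.

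By the analogue of \eqref{modp} with $h=1$, the tower $H^q(C_\bullet/p)$ is null. Thus there is $c$ such that the image of $M_{r+c}\to M_r$ lies in $pM_r$ for all $r\ge c$.

On the other hand, $A_r/A_{r'}$ is an extension of $\nu=m(m+1)/2$ complexes of $\F_p$-vector spaces. So $p^\nu$ kills its cohomology. Take $r\ge(\nu+1)c$ and $r'=r+(\nu+1)c\le pr$. By \eqref{log}, $p^\nu$ kills the cokernel of $M_{r'}\to M_r$. The image of this map lies in $p^{\nu+1}M_r$. Hence $p^\nu M_r\subseteq p^{\nu+1}M_r$, and Nakayama's lemma gives $p^\nu M_r=0$.

Since $C_r[1/p]$ does not depend on $r\ge1$ and $q$ was arbitrary, $C_1[1/p]=0$. Finally, if $\Gamma\ne1$ then $C_1(S',I')$ is bounded below, so homotopy fixed points commute with inverting $p$.
\end{proof}

\begin{proposition}\label{trace}
Let $G$ act arbitrarily on a proper $\F_p$-scheme $S$. Then $T(S)$ is bounded, has finitely generated torsion cohomology over $\Z_p[[t]][1/p]$, and lies in degrees $\ge1$. For every $\rho$, the divisor $\dv_\rho T(S)$ is that of $Z_\rho(S,p^{-m}t)$ on the open unit disc.
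\end{proposition}

\begin{proof}
If $S$ is smooth and projective, $N^0(S)$ is crystalline cohomology. The claim then follows from \eqref{T} and the crystalline Lefschetz formula \cite[VII.3]{Be} for the maps $g\,\Fr^i$, whose graphs are transverse to the diagonal.

In general we induct on $\dim S$, for all groups at once. Lemma \ref{exc} with $S'=\emptyset$ gives $T(S)\simeq T(S_{\mathrm{red}})$, so we may assume that $S$ is reduced. If $B\subset S$ is $G$-stable, closed and of smaller dimension, then by induction the claim for $S$ is equivalent to the analogous claim for $T(S,B)$ and $Z_\rho(S\setminus B,p^{-m}t)$. By Lemma \ref{exc} with $\Gamma=1$, the claim is therefore invariant under equivariant proper birational maps. So we may assume that $S$ is normal. By Frobenius reciprocity and inflation, we may further assume that $S$ is integral and that $G$ acts faithfully.

De Jong's theorem on Galois alterations \cite[Theorem 5.13]{dJ} provides the following: a smooth projective integral scheme $S_1$ with a faithful action of a finite group $G_1$, a surjection $G_1\to G$ with kernel $\Gamma$, and an equivariant alteration $S_1\to S$ such that the function field of $S_2=S_1/\Gamma$ is purely inseparable over that of $S$.

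Choose a $G$-stable effective Cartier divisor on the projective variety $S_2$ off which $S_1\to S_2$ is a $\Gamma$-torsor. Over that open set, the $L$-function of $\rho$ downstairs is the $L$-function of its inflation to $G_1$ upstairs. The smooth projective case, Lemma \ref{exc} and induction now give the claim for $S_2$. By birational invariance it holds for the normalization $S_3$ of $S$ in the function field of $S_2$.

The map $S_3\to S$ is finite and purely inseparable, and both schemes are normal. So there is a map $S\to S_3$ such that both composites are powers of the absolute Frobenius. Frobenius acts on $T(-)$ through $\varphi$. It is invertible on the kernel and cokernel of $1-p^{-m}t\varphi$ in each cohomological degree, hence on $T(-)$ by \eqref{T}. Therefore $T(S)\to T(S_3)$ is an equivalence. The two schemes have the same geometric points, so the claim holds for $S$.
\end{proof}

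\begin{corollary}\label{divisor}
In the situation of Theorem \ref{main}, for $m\ge0$ and $r\ge1$, the divisor $\dv_\rho C_r(\mc F^m(t))$ is that of $Z_\rho(Y,p^{-m}t)$ on the open unit disc.
\end{corollary}

\begin{proof}
By Proposition \ref{trace}, $T=T(\ol Y,D)$ lies in degrees $\ge1$ and has the required divisor. Truncation gives a cofiber sequence $T'\to T\to T''$. Here $T''=C_r(\mc F^m(t))[1/p]$ lies in degrees $\ge0$, while $T'$ is formed from the complexes $\tau^{<0}N^i_r$ and lies in degrees $\le0$. For $q\le0$ we have $H^{q-1}(T'')=H^q(T)=0$. Hence $T'=0$.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Propositions \ref{adm} and \ref{index}. Given (2), part (3) follows from Propositions \ref{graded} and \ref{index}(2) by taking leading coefficients. It remains to prove (2).

Put $m=\max(n,0)+2b+2$, and consider $\mc F^m(t)$ over $\Z_p[[t]]$. Compute its index by Proposition \ref{index}(2), using a factorization defined over $\Z_p$. Thus $P=P_0[[t]]$ with $P_0\in\mc P_{\Z_p}$. Modulo $t$ the Frobenius map of the pair vanishes and the logarithm is the identity, so $Q/t\simeq P_0$. By (E3), $\ind\mc F^m(t)$ has a representative $\xi(t)$ with $\xi(0)=1$.

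We have $P[1/p]=0$ and $Q[1/p]=C_r[1/p]$. By (E2) and Corollary \ref{divisor}, every component of
\[
u(t)=\xi(t)/Z_G(Y,p^{-m}t)
\]
has neither zeros nor poles on the open unit disc. Also $u(0)=1$. Let $\mathfrak M$ be the maximal order of $\zc(\Q_p[G])$. Weierstrass preparation gives $u\in1+t\,\mathfrak M[[t]]$.

Now substitute $t=p^{m-n}(1-x)$. By Proposition \ref{adm}, $\ind(\lambda_r)$ is represented by
\[
Z_G(Y,p^{-n}(1-x))\cdot v,\qquad v=u(p^{m-n}(1-x))\in1+p^{2b+2}\mathfrak M[[x]].
\]
Define $w$ componentwise by $w_\rho=\exp(\log(v_\rho)/\dim\rho)$. Since $\dim\rho$ divides $|G|$, we have $w\in1+p^{b+2}\mathfrak M[[x]]$. The formula for the central idempotents shows that $|G|\,\mathfrak M\subseteq\Z_p[G]$. So $w$ is a central unit of $\Z_p[[x]][G]$. Its reduced norm has components $w_\rho^{\dim\rho}=v_\rho$. Thus $v$ is trivial in $\mc U_{\Z_p[[x]]}$, which proves (2).
\end{proof}

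\subsection{The Finite Type Case and the Other Primes}
\begin{proof}[Proof of Corollary \ref{ft}]
If $p\nmid|G|$, then $C_r$ and $A_r$ are perfect, and $\ind(\lambda_r)=\ch(C_r)/\ch(A_r)$. By \eqref{log}, this ratio is the same for all $r\ge1$. Taking leading coefficients gives (1). Part (2) holds because $Z_G$ is multiplicative over partitions. Partitions into smooth subschemes exist by generic smoothness of $X_{\mathrm{red}}$.
\end{proof}

For a complete complex $V$ with an automorphism $\Fr$, put
\[
\Iw(V)=\fib\big(1-(1-x)\Fr:V[[x]]\to V[[x]]\big).
\]
For $\ell\ne p$, the complex $V=R\Gamma_c(Y_k,\Z_\ell(n))$ is perfect over $\Z_\ell[G]$. With $\Fr$ the geometric Frobenius, the trace formula gives $\ch(\Iw V)=Z_G(Y,p^{-n}(1-x))$, where \S2.1 is read with $\ell$ in place of $p$ \cite{Wi1}. Together with Corollary \ref{ft}, this computes the class of $Z_G^*(Y,n)$ in
\[
K_0(\Z[G],\Q[G])=\bigoplus_{\ell}K_0(\Z_\ell[G],\Q_\ell[G]),
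\]
where the sum now includes $\ell=p$. For $G=1$, it computes the special value up to sign.

Our $p$-adic complex has the same form as the $\ell$-adic one. Let $\sigma$ be the Frobenius of $W(k)$. By external products and Proposition \ref{dRW}(b), $\mc N^i_r\hat\otimes W(k)$ is the $p$-completed colimit of the complexes attached to the schemes $\ol Y\otimes\F_q$. Its divided Frobenius is $\varphi_i\otimes\sigma$, and geometric Frobenius acts by $1\otimes\sigma^{-1}$.

\begin{lemma}\label{galois}
The pair $\mc F^n(1-x)$ is obtained by applying $\Iw$ to the pair
\[
(\mc N^n\hat\otimes W(k),\ \mc N^0\hat\otimes W(k),\ \can,\ \varphi_n\otimes\sigma).
\]
In particular, the logarithms of the two pairs correspond.
\end{lemma}

\begin{proof}
Successive approximation gives a unit $\eta\in W(k)[[x]]$ with $\sigma\eta=(1-x)\eta$. The operator $1-(1-x)\sigma^{-1}$ on $W(k)[[x]]$ is then surjective, with kernel $\Z_p[[x]]\eta$. On tensors with $\eta$, the map $\varphi_n\otimes\sigma$ acts as $(1-x)\varphi_n$.
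\end{proof}

\subsection{Curves at \texorpdfstring{$s=1$}{s=1}}
For an \'etale sheaf $\mc G$ on $\ol X$, write $\Iw(\mc G)=\Iw(R\Gamma(\ol X_k,\mc G)^\wedge_p)$. For an additive subsheaf $\mc J$ of a sheaf of rings which is stable under multiplication, $1+\mc J$ denotes the \'etale sheaf of units congruent to $1$ modulo $\mc J$. We first identify the logarithm in weight one.

\begin{lemma}\label{weightone}
Let $R$ be a filtered ring whose Rees algebra is of finite type over $\F_p$, and let $C_r(R)$ and $A_r(R)$ be the towers of the pair $(N^1(R),N^0(R),\can,\varphi_1)$. For $r\ge1$ there are natural equivalences of towers
\[
A_r(R)\simeq\Fil^rR[-1],\qquad C_r(R)\simeq R\Gamma_{\mathrm{\acute et}}(R,1+\Fil^r)^\wedge_p[-1].
\]
For $r<r'\le2r$, the logarithm $(1+\Fil^r)/(1+\Fil^{r'})\to\Fil^r/\Fil^{r'}$ is $1+f\mapsto\epsilon f$, with $\epsilon\in\F_p^\times$ independent of $R$.
\end{lemma}

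\begin{proof}
The first equivalence is Proposition \ref{dRW}(b). Give $R'=R/\Fil^rR$ the image filtration. By \eqref{log} and Proposition \ref{dRW}(c), the map $R\to R'$ induces an equivalence on $C_0/C_r$. By \eqref{log} again, $C_r(R')\simeq C_h(R')$ for all $h\ge r$.

By \eqref{modp}, $C_h(R')/p$ is built from finitely many fixed shifts of $L\Omega^0_h$ and $L\Omega^1_h$. Any given cohomology group of these vanishes for $h\gg0$. Indeed, it is the degree $h$ part of a finitely generated module over the Rees algebra of $R'$, and that algebra is zero in degrees $\ge r$. Hence $C_r(R')=0$, and
\[
C_r(R)\simeq\fib\big(\Z_p(1)(R)\to\Z_p(1)(R')\big).
\]
The second equivalence now follows from $\Z_p(1)\simeq R\Gamma_{\mathrm{\acute et}}(-,\mathbb G_m)^\wedge_p[-1]$, which holds for all $\F_p$-algebras \cite[Theorem 7.5.6]{BL}.

Via $1+f\mapsto f$, the logarithm is a natural automorphism of $\Fil^rR/\Fil^{r'}R$. For $R=\F_p[z]$ with $z$ of weight $r$, this group is $\F_pz$, so the automorphism is a scalar $\epsilon$. Every $f\in\Fil^rR$ is the image of $z$ under a filtered map, which proves the last claim.
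\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Take $D=\pi^*\Sigma$ and $I=\mc O(-D)$. By Remark \ref{lci}, no truncation occurs. Choose $c$ large enough for Proposition \ref{index} and such that $\pi_*I^c\subseteq\mc L_0$. For $r>2c$ we then have
\[
\pi_*I^{r+c}\subseteq\mc L\subseteq\pi_*I^r.
\]
The complex $R\Gamma(\ol X,\mc L)$ is perfect over $\F_p[G]$, since it has finite cohomology and a bounded \v Cech complex with projective terms. We may therefore use $P=R\Gamma(\ol X,\mc L)[[x]][-1]$ and $r'=r+c$ in Proposition \ref{index}(2).

By Lemmas \ref{galois} and \ref{weightone}, the map $C_r\to A_r/P$ is, up to the scalar $\epsilon$, obtained by applying $\Iw(-)[-1]$ to the surjection
\[
\pi_*(1+I^r)\to\pi_*I^r/\mc L,\qquad1+f\mapsto f.
\]
Its kernel is $1+\mc L$. Hence $Q=\Iw(1+\mc L)[-1]$, and this complex is perfect. The formula follows from Theorem \ref{main}(2) by taking leading coefficients.
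\end{proof}

\end{document}
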